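# Classification of quasi-Hopf twistors for quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jimbo, Konno, Odake and Shiraishi solved the shifted cocycle condition for $U_q(\mathfrak g)$ by an infinite product of universal $R$ matrices. Etingof, Schedler and Schiffmann extended this product to generalized Belavin–Drinfeld triples. We prove the converse, for every complex $q$ that is not a root of unity. For any symmetrizable Kac–Moody algebra, every graded solution satisfying a first order nondegeneracy condition is gauge equivalent to such a product.

In finite type we remove both hypotheses in two cases. Every face type solution is a Weyl transform of the original product. Every constant solution, that is, every dimension-preserving fiber functor on the representations of $U_q(\mathfrak g)$, comes from a Belavin–Drinfeld triple.

## 1 Introduction

### 1.1 Twistors and elliptic algebras

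Elliptic quantum groups arise from $U_q(\mathfrak g)$ through solutions of the shifted cocycle condition
$$F^{(12)}(\lambda)\,(\Delta\otimes\mathrm{id})F(\lambda)=F^{(23)}(\lambda+h^{(1)})\,(\mathrm{id}\otimes\Delta)F(\lambda).\tag{1.1}$$
Building on Babelon, Bernard and Billey [2] and Frønsdal [3], Jimbo, Konno, Odake and Shiraishi [1] wrote the face and vertex type solutions as infinite products. The face type solution also satisfies a linear equation [4], and it is the fusion operator of Verma modules [5]. Etingof, Schedler and Schiffmann [6] replaced the diagram automorphism in the product by a generalized Belavin–Drinfeld triple. The Kac–Moody version is in [7].

These are existence theorems. The uniqueness statements in [3, 4, 6, 7] concern a prescribed triangular ansatz or an auxiliary linear equation.

### 1.2 The classification problem

For simple Lie algebras, the classical counterpart of the converse is due to Belavin and Drinfeld [8] and Schiffmann [9]. Over $\mathbb C[[\hbar]]$ one can use the classical limit; see [10] for the constant case. For a numerical $q$ there is no such limit, and the closest results I know are the following.

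Hoshino [11] classified, in type $A$, the module categories that correspond to face type solutions. He also constructed the expected family in every finite type, and he treats Levi subgroups, which I do not consider. Constant solutions lead to Woronowicz's problem of finding all quantum groups with a given representation theory. Ohn [12] treated $SL(3)$ by direct computation. Neshveyev and Yamashita [13] classified the *unitary* solutions for $q>0$, $q\neq1$, and left aside the non-unitary problem for $SL(n)$, $n\ge4$.

### 1.3 The present work

We prove three results.

1. For every symmetrizable $\mathfrak g$, the nondegenerate graded solutions of (1.1) are exactly the infinite products, up to gauge. We give complete invariants (Theorem 2.4). The face and vertex types are both included.
2. For $\mathfrak g$ of any finite type, we find all face type solutions (Theorem 2.5).
3. For $\mathfrak g$ of any finite type, we find all constant solutions (Theorem 2.6). This is the Belavin–Drinfeld theorem for a numerical $q$.

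No triangularity, unitarity or analytic dependence on $\lambda$ is assumed. In infinite type the nondegeneracy hypothesis cannot be dropped (subsection 5.3), and I do not classify the degenerate solutions there.

Several ideas are borrowed. The products are those of [1, 6, 7], and their cocycle property is proved by the induction of [1]. The recursion in subsection 3.2 is a form of Frønsdal's [3]. Testing a cocycle on intertwiners with large highest weights goes back to [5, 14]. The square of the antipode is the first invariant in [12, 13] too. The reflections in Lemma 4.2 follow the treatment of coideal subalgebras in [15].

Section 2 contains the definitions, the theorems and the existence proof. The converse is proved in Section 3, and finite type is treated in Section 4. Section 5 gives examples. Two auxiliary lemmas are proved in the Appendix.

## 2 Quasi-Hopf twistors

### 2.1 Quantum groups

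Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with simple roots $\alpha_i$ $(i\in I)$ and Weyl group $W$. Fix a lattice $P$ containing the $\alpha_i$ as independent elements, with a symmetric $\mathbb Q$-valued invariant form. We require that $d_i=(\alpha_i,\alpha_i)/2\in\mathbb Z_{>0}$, that $(P,\alpha_i)\subset d_i\mathbb Z$, and that some $\rho\in P$ satisfies $(\rho,\alpha_i)=d_i$ for all $i$. *Finite type* means that the form is positive definite. Put $Q^+=\sum\mathbb Z_{\ge0}\alpha_i$.

Let $q=e^\hbar\in\mathbb C^\times$ not be a root of unity. Write $q^x=e^{\hbar x}$ and $q_i=q^{d_i}$. The algebra $U$ is generated by $e_i,f_i$ and the group $\mathbb T=\mathrm{Hom}(P,\mathbb C^\times)$, with the usual commutation relations. Here $t_\beta=q^{(\beta,\cdot)}$ and $t_i=t_{\alpha_i}$. The halves $U^\pm$ are taken modulo the radical of the Drinfeld pairing, which in finite type amounts to the Serre relations. As in [1],
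$$\Delta e_i=e_i\otimes1+t_i\otimes e_i,\qquad \Delta f_i=f_i\otimes t_i^{-1}+1\otimes f_i,$$
$$\mathcal R=q^{-\Omega}\mathcal C,\qquad \mathcal C=\sum_{\beta\in Q^+}q^{(\beta,\beta)}(t_\beta^{-1}\otimes t_\beta)\,\mathcal C_\beta .$$
The operator $\Omega$ is the inner product of the two weights, and $\mathcal C_\beta\in U^+_\beta\otimes U^-_{-\beta}$ is the canonical element.

Let $\mathcal O$ be the category of integrable $P$-graded modules with finite dimensional weight spaces, whose weights lie in finitely many sets $\mu-Q^+$. It is semisimple [16, 17]. Its simple objects $V_\nu$ $(\nu\in P^+)$ have highest vectors $v_\nu$ and dual covectors $v_\nu^*$. We write $\nu\gg0$ when all $(\nu,\alpha_i)$ are large. Two standard facts will be used (cf. [5, 16]).

* For fixed $\beta$ and $\nu\gg0$, the maps $y\mapsto yv_\nu$ and $x\mapsto v_\nu^*x$ identify $U^-_{-\beta}$ and $U^+_\beta$ with $V_\nu[\nu-\beta]$ and its dual.
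* For $v\in V[\mu]$, $\xi\in V[\mu]^*$ and $\nu\gg0$, there are unique intertwiners $\Phi^v:V_{\mu+\nu}\to V\otimes V_\nu$ and $\Psi^\xi:V_\nu\otimes V\to V_{\nu+\mu}$ such that
$$(1\otimes v_\nu^*)\Phi^vv_{\mu+\nu}=v,\qquad v^*_{\nu+\mu}\Psi^\xi(v_\nu\otimes\cdot)=\xi .\tag{2.1}$$

### 2.2 Twistors

Fix a subgroup $P_0\subset P$ and put $\Lambda=P/P_0$.

**Definition 2.1 (Twistor).** A *twistor* is a family of invertible operators $F(\lambda)$, $\lambda\in\Lambda$, on the products $V\otimes V'$, natural in $V,V'\in\mathcal O$. It must preserve the total weight modulo $P_0$, equal $1$ when a factor is trivial, and satisfy (1.1).

A *gauge transformation* is a family $\gamma(\lambda)$ of natural linear automorphisms of the objects of $\mathcal O$, preserving weights modulo $P_0$ and equal to $1$ on the trivial module. It acts by
$$F(\lambda)\mapsto\gamma^{(1)}(\lambda)\,\gamma^{(2)}(\lambda+h^{(1)})\,F(\lambda)\,\Delta\gamma(\lambda)^{-1}.$$

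The *face type* is the case $P_0=0$. A solution depending on a continuous variable gives such a twistor on each coset $\lambda_0+P$ where it is defined and invertible. The *vertex type* is the case where $\mathfrak g$ is affine and $P_0$ consists of the weights of level zero. For $P_0=P$ the twistor is *constant*. In finite type, gauge classes of constant twistors are the same as isomorphism classes of dimension-preserving fiber functors on $\mathcal O$.

Fix a homomorphism $\deg:P\to\mathbb R$ with $n_i=\deg\alpha_i>0$. Let $V_\nu(n)$ be the part of $V_\nu$ of degree $\deg\nu-n$, and set $R(\lambda)=F^{(21)}(\lambda)\mathcal RF(\lambda)^{-1}$.

**Definition 2.2 (Nondegeneracy).** A twistor or gauge transformation is *graded* if it preserves the total degree. A graded twistor is *nondegenerate* if the block
$$V_\nu(n_i)\otimes v_\nu\longrightarrow v_\nu\otimes V_\nu(n_i)$$
of $R(\lambda)^{-1}$ is invertible for all $i$, all $\lambda$ and $\nu\gg0$.

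This condition is invariant under graded gauge transformations. For the principal grading $n_i=1$, it concerns a single $I\times I$ matrix.

### 2.3 The infinite product

For each alternating bicharacter $\omega$ of $P_0$, fix an alternating form $s:P\times P\to\mathbb C$ with $q^{2s}=\omega$ on $P_0$. Take $s=0$ if $\omega=1$. An operator $F=Jq^s$ is a twistor exactly when $J$ is a twistor for the coproduct $\Delta_s=q^s\Delta(\cdot)q^{-s}$.

Put $u_\beta=q^{s(\beta,\cdot)}$, $a_\beta=u_\beta^2t_\beta^{-1}$ and $b_\beta=u_\beta^2t_\beta$. For $x\in U^+_\beta$ and $y\in U^-_{-\beta}$, let $\hat x=xt_\beta^{-1}u_\beta$ and $\hat y=t_\beta u_\beta y$. These elements span algebras $N^+$ and $N^-$, with generators $X_i=(q_i-q_i^{-1})\hat e_i$ and $Y_i=\hat f_i$. Writing $a_i=a_{\alpha_i}$ and $b_i=b_{\alpha_i}$, we have
$$[X_i,Y_j]=\delta_{ij}(b_i-a_i),\tag{2.2}$$
$$\Delta_sX_i=X_i\otimes a_i+1\otimes X_i,\qquad\Delta_sY_i=Y_i\otimes1+b_i\otimes Y_i.\tag{2.3}$$
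Set
$$\Xi=q^s\mathcal C^{-1}q^{-s}=\Big(\sum_\beta\hat{\mathcal C}_\beta\Big)^{-1}=1+\sum_iX_i\otimes Y_i+\cdots,$$
with components $\Xi[\beta]\in N^+_\beta\otimes N^-_{-\beta}$. Let $\Xi_a=\sum\Xi[\beta]^{(13)}a_\beta^{(2)}$ and $\Xi_b=\sum\Xi[\beta]^{(13)}b_\beta^{(2)}$. The identities for $\mathcal R$ become
$$(\Delta_s\otimes\mathrm{id})\Xi=\Xi^{(23)}\Xi_a,\quad(\mathrm{id}\otimes\Delta_s)\Xi=\Xi^{(12)}\Xi_b,\quad\Xi^{(23)}\Xi_a\Xi^{(12)}=\Xi^{(12)}\Xi_b\Xi^{(23)}.\tag{2.4}$$
The coproduct $\bar\Delta=\Xi^{-1}\Delta_s(\cdot)\Xi$ is given by (2.3) with $a_i$ and $b_i$ exchanged.

Let $\mathcal A$ be the algebra of all functions on $\Lambda$. Let $B=\mathcal A\ltimes N^+$, with $X_i\theta=\theta(\cdot-\alpha_i)X_i$ for $\theta\in\mathcal A$. For a given $\lambda$, it acts on modules by $\theta\mapsto\theta(\lambda+h)$. We always write functions on the left, so an element $x\in B$ has a value $x(m)\in N^+$ at each $m\in\Lambda$.

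A bijection $\tau:I_1\to I_2$ between subsets of $I$ is *admissible* for $\omega$ if each $\delta_j=\alpha_{\tau j}-\alpha_j$ lies in $P_0$, has degree $0$, and satisfies
$$\omega(\delta_j,\mu)=q^{(\alpha_j+\alpha_{\tau j},\,\mu)}\qquad(\mu\in P_0).\tag{2.5}$$
Condition (2.5) says that $\chi_j=b_j/a_{\tau j}$ is trivial on $P_0$, so that $\chi_j\in\mathcal A$. From $\omega(\delta_j,\delta_k)\omega(\delta_k,\delta_j)=1$ we get $(\alpha_{\tau j},\alpha_{\tau k})=(\alpha_j,\alpha_k)$. Thus $\tau$ is a generalized Belavin–Drinfeld triple.

Given $z=(z_j)_{j\in I_1}$, let $\varphi$ be the endomorphism of $B$ which fixes $\mathcal A$ and satisfies
$$\varphi(X_j)=z_j\chi_jX_{\tau j}\quad(j\in I_1),\qquad\varphi(X_j)=0\quad(j\notin I_1).$$
Its existence is checked in Lemma 2.7.

**Definition 2.3 (Product twistor).**
$$F_{\omega,\tau,z}=J\,q^s,\qquad J=\cdots J_3J_2J_1,\qquad J_k=(\varphi^k\otimes\mathrm{id})\,\Xi .\tag{2.6}$$

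This is a formal series in $z$ satisfying
$$J=(\varphi\otimes\mathrm{id})(J\,\Xi).\tag{2.7}$$
For each $m$ and each degree, (2.7) is a finite linear system which is invertible at $z=0$. So the coefficients of $J(m)$ are rational in $z$. We call $z\in(\mathbb C^\times)^{I_1}$ *regular* if none of them has a pole at $z$. If $\tau$ has no cycle, the product is finite and every $z$ is regular.

We can now state the main theorem.

**Theorem 2.4.** *Let $\mathfrak g$ be symmetrizable and $P_0$ arbitrary.*

1. *If $\tau$ is admissible and $z$ is regular, then $F_{\omega,\tau,z}$ is a nondegenerate graded twistor.*
2. *Every nondegenerate graded twistor is carried to one of these by a graded gauge transformation.*
3. *A complete set of invariants under graded gauge transformations consists of $\omega$, $\tau$, and the products of the $z_j$ over the cycles of $\tau$.*

For $P_0=0$ we have $\omega=1$, and $\tau$ is the identity of $I_1$. We then put $z_j=0$ for $j\notin I_1$ and write $F_z$. For $w\in W$, choose a natural linear automorphism $T_w$ mapping each $V[\mu]$ onto $V[w\mu]$. The *Weyl transform*
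$$F^w(\lambda)=(T_w\otimes T_w)^{-1}F(w\lambda)\,\Delta(T_w)$$
is again a face type twistor.

**Theorem 2.5.** *In finite type, every face type twistor is gauge equivalent to $F_z^w$ for some $w\in W$ and some regular $z\in\mathbb C^I$. Moreover, $z$ is regular if and only if $z^\alpha\notin q^{(\alpha,\alpha)\mathbb Z}$ for every positive root $\alpha$.*

Here $z^\alpha=\prod z_i^{k_i}$ for $\alpha=\sum k_i\alpha_i$.

**Theorem 2.6.** *In finite type, the map $(\omega,\tau)\mapsto F_{\omega,\tau,(1,\dots,1)}$ is a bijection onto the set of gauge classes of constant twistors. Here $\omega$ runs over the alternating bicharacters of $P$, and $\tau$ over the Belavin–Drinfeld triples (isometries without cycles) satisfying (2.5) with $P_0=P$.*

### 2.4 Proof of the shifted cocycle condition

Let $B'=\mathcal A\ltimes N^-$, with $Y_i\theta=\theta(\cdot-\alpha_i)Y_i$.

**Lemma 2.7.** *The endomorphism $\varphi$ exists. There is also an endomorphism $\varphi'$ of $B'$ fixing $\mathcal A$, with $\varphi'(Y_{\tau j})=z_j\chi_jY_j$ and $\varphi'(Y_i)=0$ for $i\notin I_2$. If the two copies of $\mathcal A$ are identified, then $(\varphi\otimes\mathrm{id})\Xi=(\mathrm{id}\otimes\varphi')\Xi$.*

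*Proof.* For $\beta,\beta'$ supported in $I_1$, put $\chi_\beta=b_\beta/a_{\tau\beta}$ and
$$\epsilon(\beta,\beta')=\chi_{\beta'}(\beta)^{-1}q^{s(\tau\beta,\tau\beta')-s(\beta,\beta')}.$$
We have $\chi_{\beta'}(\beta)=\chi_{\beta'}(\tau\beta)$. The definitions give $\chi_\beta(\beta')/\chi_{\beta'}(\tau\beta)=q^{2s(\beta,\beta')-2s(\tau\beta,\tau\beta')}$. Hence the bicharacter $\epsilon$ is symmetric, and there are constants $c_\beta$ with $c_{\alpha_j}=1$ and $c_{\beta+\beta'}=c_\beta c_{\beta'}\epsilon(\beta,\beta')$.

The isometry $\tau$ identifies the subalgebras of $U^\pm$ attached to $I_1$ and $I_2$, together with their canonical elements. For $x\in U^+_\beta$ and $y\in U^-_{-\beta}$, define
$$\varphi(\hat x)=c_\beta z^\beta\chi_\beta\,\widehat{\tau x},\qquad\varphi'(\widehat{\tau y})=c_\beta z^\beta\chi_\beta\,\hat y,$$
and let both maps vanish on the remaining weights. They are multiplicative, because
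$$\hat x\hat x'=q^{s(\beta,\beta')-(\beta,\beta')}\widehat{xx'},\qquad\hat y\hat y'=q^{(\beta,\beta')-s(\beta,\beta')}\widehat{yy'}.$$
Since $\Xi$ is obtained by applying the hats to $\mathcal C^{-1}$ stripped of its Cartan factors, and the latter is compatible with $\tau$, the last assertion follows. ∎

Let $B'$ act on the last tensor factor by $\theta\mapsto\theta(\lambda'-h)$, and restrict to vectors of total weight $\lambda'-\lambda$ modulo $P_0$. On a triple product, functions in $B$ are then evaluated at $\lambda+h^{(1)}$, and functions in $B'$ at $\lambda+h^{(1)}+h^{(2)}$. Since $\chi_\beta a_{\tau\beta}=b_\beta$, the lemma gives
$$(\mathrm{id}\otimes\mathrm{id}\otimes\varphi')\,\Xi_a=(\varphi\otimes\mathrm{id}\otimes\mathrm{id})\,\Xi_b .$$
Put $G_{k,l}=(\varphi^k\otimes\mathrm{id}\otimes\varphi'^{\,l})\Xi_b$, and abbreviate $J_l^{(23)}=J_l^{(23)}(\lambda+h^{(1)})$. Applying powers of $\varphi$ and $\varphi'$ to (2.4), we obtain
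$$(\mathrm{id}\otimes\Delta_s)J_k=J_k^{(12)}G_{k,0},\qquad(\Delta_s\otimes\mathrm{id})J_l=J_l^{(23)}G_{1,l-1},$$
$$J_l^{(23)}G_{k+1,l-1}J_k^{(12)}=J_k^{(12)}G_{k,l}J_l^{(23)}.$$
Let $\Pi_l=\cdots(J_2^{(12)}G_{2,l})(J_1^{(12)}G_{1,l})$, so that $\Pi_0=(\mathrm{id}\otimes\Delta_s)J$. Moving $J_l^{(23)}$ through $\Pi_{l-1}$ by the last relation gives
$$J_l^{(23)}\Pi_{l-1}=\Pi_l\cdot(\Delta_s\otimes\mathrm{id})J_l .$$
Since $G_{k,l}=1+O(z^{k+l})$, we have $\Pi_l\to J^{(12)}$ as $l\to\infty$. Iteration therefore proves (1.1) for formal $z$. By rationality it holds for regular $z$. Nondegeneracy is checked in subsection 3.3.

## 3 Proof of the converse

### 3.1 Normal form

Call a graded twistor *normal* if it equals $Jq^s$, where $s$ is one of the chosen forms and $J\in B\,\hat\otimes\,N^-$ is $1$ plus terms of positive degree in $B$.

**Proposition 3.1.** *Every graded twistor is carried to a normal one by a graded gauge transformation.*

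*Proof.* **Step 1: highest vectors.** Since $F$ is graded, it acts on $v_\nu\otimes v_{\nu'}$ by a scalar $\sigma(\lambda;\nu,\nu')$. By (1.1), $\sigma$ is a 2-cocycle of the monoid $P^+$ with values in $\mathcal A^\times$. The extension of $P^+$ that it defines is cancellative, and any two of its elements commute up to $\mathcal A^\times$. So it has a group of fractions, which is an extension of $P$ by $\mathcal A^\times$.

By Shapiro's lemma, $H^2(P,\mathcal A^\times)=H^2(P_0,\mathbb C^\times)$, the group of alternating bicharacters of $P_0$. This defines an invariant $\omega$ of $F$. After a gauge transformation which is scalar on each $V_\nu$, we have $\sigma=q^s$. Then $J=Fq^{-s}$ fixes $v_\nu\otimes v_{\nu'}$ and $v^*_\nu\otimes v^*_{\nu'}$.

From now on, tensor products and (2.1) refer to $\Delta_s$. We write $J^{(12,3)}$ and $J^{(1,23)}$ for the two coproducts of $J$.

**Step 2: a canonical gauge.** For $v\in V[\mu]$, $\xi\in V[\mu']^*$ and $\nu,\nu'\gg0$, set
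$$\eta_\nu(\lambda)v=(1\otimes v_\nu^*)J(\lambda)\Phi^vv_{\mu+\nu},\qquad\zeta_{\nu'}(\lambda)\xi=v^*_{\nu'+\mu'}\Psi^\xi J(\lambda-\nu')^{-1}(v_{\nu'}\otimes\cdot).$$
On $V_{\nu'}\otimes V\otimes V_\nu$, write (1.1) at $\lambda_0=\lambda-\nu'$ in the form
$$J^{(12)}(\lambda_0)^{-1}J^{(23)}(\lambda_0+h^{(1)})=J^{(12,3)}(\lambda_0)\,J^{(1,23)}(\lambda_0)^{-1}.$$
Take the matrix element between the vector $v_{\nu'}\otimes\Phi^vv_{\mu+\nu}$ and the covector $v^*_{\nu'+\mu'}\Psi^\xi\otimes v_\nu^*$. By naturality and Step 1, $J^{(1,23)}$ fixes the vector and $J^{(12,3)}$ fixes the covector. Hence
$$\langle\zeta_{\nu'}(\lambda)\xi,\ \eta_\nu(\lambda)v\rangle=\langle\xi,v\rangle .$$
The subspaces of fixed degree are finite dimensional. So $\eta=\eta_\nu$ is invertible and independent of $\nu\gg0$. It is a graded gauge transformation fixing the highest vectors. After gauging by $\eta^{-1}$, the new twistor has $\eta=1$.

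**Step 3: triangularity.** Take weight vectors $v\in V$ and $v'\in V'$. Apply $(1\otimes\Phi^{v'})\Phi^v$ to the highest vector, obtaining a singular vector $u\in V\otimes V'\otimes V_\nu$. The vector $x=(1\otimes1\otimes v_\nu^*)u$ equals $v\otimes v'$ plus terms whose first factor has higher degree.

Now apply (1.1) to $u$, followed by $1\otimes1\otimes v_\nu^*$. Since $\eta=1$, the left side gives $J(\lambda)x$. The right side gives $v\otimes v'$ plus terms of the same kind as before. Thus $J-1$ strictly raises the degree of the first factor. In particular, $J(v_\nu\otimes\cdot)=v_\nu\otimes\cdot$ and $(1\otimes v_\nu^*)J=1\otimes v_\nu^*$. Inserting these in (1.1), we find
$$(1\otimes1\otimes v_\nu^*)J^{(1,23)}=J^{(12)}(1\otimes1\otimes v_\nu^*),\qquad J^{(12,3)}(\lambda)(v_\nu\otimes\cdot)=v_\nu\otimes J(\lambda+\nu)(\cdot).\tag{3.1}$$

**Step 4: the two factors.** Let $Y$ be a homogeneous matrix element of $J(\lambda)$ in the first factor. It is a natural operator, and by (3.1) it commutes with the maps $1\otimes v_\nu^*$. Elements of $N^-$ have the same property.

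Write $Yv_\nu=y_\nu v_\nu$ with $y_\nu\in N^-$, for $\nu\gg0$. The embedding $V_{\nu+\nu'}\subset V_\nu\otimes V_{\nu'}$ shows that $y_{\nu+\nu'}=y_\nu$, so $y_\nu=y$ is constant. Then $Y-y$ kills $\Phi^vv_{\mu+\nu}$, and hence kills $v$. Thus $Y=y$, and we may write $J=\sum_yJ_y(\lambda)\otimes y$ over a homogeneous basis of $N^-$.

By (3.1), each $X=J_y$ satisfies $X(\lambda)(v_\nu\otimes v)=v_\nu\otimes X(\lambda+\nu)v$. So do the elements of $B$. Write $v_\nu^*X(\lambda)=v_\nu^*x(\lambda,\nu)$ with $x(\lambda,\nu)\in N^+$. The projection $V_{\nu'}\otimes V_\nu\to V_{\nu'+\nu}$ gives $x(\lambda,\nu+\nu')=x(\lambda+\nu',\nu)$. So $x$ depends only on $\lambda+\nu$, and defines an element of $B$.

The difference $X-x$ is killed by every $v_\nu^*$ with $\nu\gg0$. Hence it is killed by $v^*_{\nu+\mu}\Psi^\xi$, and therefore by $\xi$. Thus $X=x\in B$. ∎

### 3.2 The recursion relation

Let $Jq^s$ be normal, and put $K=J\,\Xi$. By (2.4), $K$ satisfies (1.1) for $\bar\Delta$. Moreover
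$$R(\lambda)^{-1}=K\,q^{2s+\Omega}\,(J^{(21)})^{-1}.\tag{3.2}$$
Let $Z_j\in B$ be the coefficient of $Y_j$ in $K$, and write
$$Z_j=\sum_iM_{ij}X_i+(\text{products of at least two }X\text{'s}),\qquad M_{ij}\in\mathcal A .$$
The matrix $M$ is block diagonal: $M_{ij}=0$ unless $n_i=n_j$ and $\alpha_i-\alpha_j\in P_0$.

Regard $K(m)$ as a graded map $K_m:(N^-)^*\to N^+$. Since $J^{(21)}$ fixes $v\otimes v_\nu$, (3.2) shows that nondegeneracy means bijectivity of all $K_m$ in the degrees $n_i$.

For fixed $m$, make $N^+$ a right $B$-module by $x\cdot x'=(xx')(m)$. Let $Z\mapsto Z^\nu$ be the automorphism of $B$ given by $\theta\mapsto\theta(\cdot+\nu)$ and $X_i\mapsto b_i(\nu)X_i$. Define $\partial_j$ by
$$\bar\Delta y=y\otimes1+\sum_j\partial_j(y)a_j\otimes Y_j+\cdots .$$
In any bounded range of degrees, and for $\nu\gg0$, define $D_j:N^-\to N^-$ by
$$D_j(y)\,v_\nu=Z_j\,yv_\nu+a_j(\nu)\,\partial_j(y)v_\nu ,$$
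where the functions in $Z_j$ are evaluated at $m+h$.

**Lemma 3.2.** *For $\xi\in(N^-)^*$ we have*
$$K_m(\xi\circ D_j)=K_m(\xi)\cdot Z_j^\nu.\tag{3.3}$$

*Proof.* In (1.1) for $K$, take the matrix element from $v_\rho$ to $Y_jv_\rho$ in the third factor. The result is
$$K\,\bar\Delta(Z_j)=Z_j^{(2)}K+(\mathrm{id}\otimes\partial_j)(K)\,a_j^{(2)},$$
where the functions in $Z_j$ are evaluated at $\lambda+h^{(1)}+h^{(2)}$. Apply this to $v\otimes v_\nu$, and use $\bar\Delta(Z_j)(v\otimes v_\nu)=Z_j^\nu v\otimes v_\nu$. ∎

Starting from the counit $\varepsilon$, we get
$$K_m(\varepsilon\circ D_{j_1}\circ\cdots\circ D_{j_k})=(Z^\nu_{j_1}\cdots Z^\nu_{j_k})(m).\tag{3.4}$$

**Lemma 3.3.** *A normal twistor is nondegenerate if and only if every $M(m)$ is invertible. In that case every $K_m$ is bijective, and $Z_j=\sum_iM_{ij}X_i$.*

*Proof.* Suppose the blocks of $M$ of degree less than $n$ are invertible. Then the $Z_j^\nu$ with $n_j<n$ generate, together with $\mathcal A$, the same algebra as the $X_j$ with $n_j<n$. By (3.4), $K_m$ is surjective, hence bijective, in degrees less than $n$. This proves the "if" part and the bijectivity.

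Under the same assumption, the span $N^+_{\rm dec}$ of the products of degree $n$ is the degree $n$ part of $\sum_{n_j<n}N^+\cdot Z_j^\nu$. Let $\psi$ be a functional on the degree $n$ part of $N^+$. By (3.3), $(\psi\otimes\mathrm{id})K(m)$ is killed by all $D_j$ with $n_j<n$ if and only if $\psi$ vanishes on $N^+_{\rm dec}$.

Each $Y_k$ with $n_k=n$ is killed by these $D_j$, since $X_k$ does not occur in $Z_j$. The number of such $Y_k$ is the codimension of $N^+_{\rm dec}$. So if $K_m$ is bijective in degree $n$, the coefficients in $K(m)$ of the $X_i$ with $n_i=n$ form a basis of the span of these $Y_k$. In particular the degree $n$ blocks of $M(m)$ are invertible. Induction on $n$ proves the "only if" part. It also shows that the coefficient of each $X_i$ in $K$ is linear in the $Y_k$.

To exchange the roles of $X$ and $Y$, pass to graded duals and reverse the order of tensor products. The operators $X_i'=Y_i^t$ and $Y_i'=-X_i^t$ satisfy (2.2) and the formulas for $\bar\Delta$, with $(a,b)$ replaced by $(b,a)$. The operator
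$$K'(\lambda)=\big((K(-\lambda-h^{(1)}-h^{(2)})^{-1})^t\big)^{(21)}$$
satisfies (1.1) and has the same triangular form. Its matrix $M'_{ji}(m)=M_{ij}(\alpha_i-m)$ is invertible. By what we have just proved, the coefficient of $X_j'$ in $K'$ is linear. Up to a change of argument this coefficient is $-Z_j^t$. ∎

Whenever the $Z_j$ are linear, the case $k=1$ of (3.4) and the relation (2.2) give
$$b(\nu)M(m+\nu)=M(m)\big[(b(\nu)-a(\nu))M(m+\nu)+a(\nu)\big]\qquad(\nu\gg0),\tag{3.5}$$
where $a=\mathrm{diag}(a_i)$ and $b=\mathrm{diag}(b_i)$.

### 3.3 Proof of Theorem 2.4

**Part 1.** Let $L$ be the matrix with entries $L_{\tau j,j}=z_j\chi_j$ and zeros elsewhere. The linear terms of (2.7) give $(1-L)M=1$. So $F_{\omega,\tau,z}$ is nondegenerate by Lemma 3.3.

**Part 2.** By Proposition 3.1 we may take $F$ normal. Put $L=1-M^{-1}$. Then (3.5) becomes linear:
$$L(m+\nu)=a(\nu)^{-1}L(m)\,b(\nu).$$
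Every weight is a difference of large ones, so $L_{ij}=z_{ij}\,b_j/a_i$ with constants $z_{ij}$. If $z_{ij}\ne0$, then $n_i=n_j$, $\alpha_i-\alpha_j\in P_0$, and $a_i=b_j$ on $P_0$.

Suppose $z_{ij}$ and $z_{i'j}$ are both nonzero. Then $\delta=\alpha_i-\alpha_{i'}$ lies in $P_0$, and $1=a_\delta(\delta)=q^{-(\delta,\delta)}$. Since $(\delta,\delta)>0$ for $i\ne i'$, we get $i=i'$. The same argument with $b$ applies to rows. So the nonzero entries define an admissible $\tau$ and a point $z^0\in(\mathbb C^\times)^{I_1}$.

It remains to compare $F$ with the product. Fix $m$ and a degree. The product twistor with generic $z$ satisfies (3.4) with $M=(1-L)^{-1}$. The covectors on the left of (3.4) and the vectors on the right are rational in $z$ and regular at $z^0$. At $z^0$ they are those of $F$, and by Lemma 3.3 these covectors span the given degree of $(N^-)^*$. By Cramer's rule, the map $K_m$ of the product is regular at $z^0$, where it equals that of $F$. Thus $z^0$ is regular and $F=F_{\omega,\tau,z^0}$.

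**Part 3.** We saw in Step 1 that $\omega$ is an invariant. Let $\gamma$ relate two normal twistors with the same $s$. Its eigenvalues on the highest vectors form a 1-cocycle of $P^+$, which extends to $P$. Since $H^1(P,\mathcal A^\times)=\mathrm{Hom}(P_0,\mathbb C^\times)$, they have the form $t(\nu)\theta(\lambda+\nu)/\theta(\lambda)$ with $t\in\mathbb T$ and $\theta\in\mathcal A^\times$.

The gauge transformation $\theta(\lambda+h)/\theta(\lambda)$ fixes every twistor. The transformation $t$ preserves normality and replaces $z_j$ by $t(\delta_j)z_j$. After removing these two, $\gamma$ fixes the highest vectors, so it changes $\eta$ to $\gamma\eta$. Normal twistors have $\eta=1$, hence $\gamma=1$.

Finally, the $t(\alpha_i)$ are arbitrary. So the orbits of $z_j\mapsto t(\delta_j)z_j$ are classified by the products over cycles. ∎

## 4 The case of finite type

### 4.1 Face type twistors

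*Proof of Theorem 2.5.* Let $F$ be a face type twistor, and let $v_{w\rho}\in V_\rho$ be the extremal vectors. Write $w\to w'$ if, for every $\lambda$, there are $V$ and $v\in V$ such that $R(\lambda)^{-1}(v\otimes v_{w\rho})$ has a nonzero component in $V\otimes v_{w'\rho}$.

This relation is reflexive. It is also transitive. Indeed, (1.1) implies [1, §4.2]
$$F^{(12)}(\lambda)\,(\Delta\otimes\mathrm{id})R(\lambda)^{-1}\,F^{(12)}(\lambda+h^{(3)})^{-1}=R^{(23)}(\lambda+h^{(1)})^{-1}R^{(13)}(\lambda)^{-1}.$$
On the right, fixing the weights in the first factor fixes the intermediate weight in $V_\rho$, and extremal weight spaces are one dimensional.

Choose $w$ for which the set $\{w':w\to w'\}$ is maximal. We claim that $F^w$ is nondegenerate. In its normal form $Z_j=M_{jj}X_j$ for weight reasons, so (3.5) applies. If $M_{ii}$ vanishes somewhere, (3.5) shows that it vanishes identically. Then $w\not\to ws_i$ by (3.2).

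Consider the inverse $R$ matrix of $F^w$ on the plane spanned by $f_iv_\rho\otimes v_\rho$ and $v_\rho\otimes f_iv_\rho$. The sum of its two off-diagonal entries is the trace of the inverse braiding. This trace is unchanged by twisting, and is nonzero for $\mathcal R$. One entry vanishes for all $\lambda$, so the other never does. Hence $ws_i\to w$, which contradicts maximality. Theorem 2.4 now applies to $F^w$.

It remains to determine the regular $z$. Put $L_j(m)=z_jq^{2(m,\alpha_j)}$. By subsection 3.3, $z$ is regular exactly when, for every $m$, all $L_j(m)\neq1$ and the $D_j$ have no common kernel in nonzero degree. Define $\partial_j'$ by $[X_j,y]=\partial'_j(y)b_j-\partial_j(y)a_j$. On $N^-_{-\beta}$, the operator $D_j$ is a nonzero multiple of
$$\partial_j'-L_j(m)\,q^{-2(\alpha_j,\beta-\alpha_j)}\,\partial_j .$$
Reversing the order of monomials turns this into a multiple of $\partial_j-L_j(m)\partial'_j$. Up to a scalar, that is the action of $X_j$ on the Verma module with highest weight $t_j^2=L_j(m)$.

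By [18], the Shapovalov determinant in weight $-\beta$ is, up to a monomial and a nonzero constant,
$$\prod_{\alpha>0}\prod_{n\ge1}\big(1-L(m)^\alpha q^{2(\rho,\alpha)-n(\alpha,\alpha)}\big)^{p(\beta-n\alpha)},$$
where $p$ is Kostant's partition function. In our normalization the determinant is a polynomial which is nonzero at $L=0$, so no monomial occurs. Letting $m$ run over $P$ gives the stated condition. ∎

### 4.2 Constant twistors

Let $P_0=P$ and $\deg=(\rho,\cdot)$. Embed $U$ in $\hat U=\prod_\nu\mathrm{End}\,V_\nu$. The *right legs* of an element of $\hat U\hat\otimes\hat U$ are the elements of $\hat U$ obtained by taking a matrix element in the first factor. *Left legs* are defined likewise.

We attach two objects to a constant twistor $F$. The first is the closed span $H$ of the right legs of $R_F^{-1}$, where $R_F=F^{(21)}\mathcal RF^{-1}$. By the hexagon identities, $H$ is a subalgebra and $F\Delta(H)F^{-1}\subset H\hat\otimes H$. Being a closed subalgebra, it also contains the right legs of $R_F$.

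The second is the twisted pivotal element
$$g_F=q^{2\rho}S(u)u^{-1},\qquad u=\sum F'S(F''),\quad\text{where } F=\sum F'\otimes F''.$$
It is group-like for the twisted coproduct. Its trace on $V$ equals that of $q^{2\rho}$, because both compute the same categorical dimension. A gauge transformation conjugates $H$ and $g_F$.

**Lemma 4.1.** *Every constant twistor is gauge equivalent to a normal one for which $g_F$ has semisimple part $q^{2\rho}$.*

*Proof.* By Lemma A.1, $g_F$ and $q^{2\rho}$ have the same eigenvalues on each $V_\nu$, with multiplicities. So a gauge transformation makes the semisimple part of $g_F$ equal to $q^{2\rho}$. From $F\Delta(g_F)=(g_F\otimes g_F)F$ it follows that $F$ is graded. Apply Proposition 3.1. ∎

Let $U^{\le0}$ be generated by $\mathbb T$ and the $f_i$. For $I'\subset I$, let $U(\mathfrak p_{I'})$ be generated by $U^{\le0}$ and the $e_i$ with $i\in I'$.

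**Lemma 4.2.** *After a gauge transformation, there is a subset $I'$ such that $H\cap U=U(\mathfrak p_{I'})$, and this algebra contains all legs of $F^{\pm1}$.*

*Proof.* Put $G=F\mathcal R^{-1}$. It is a twistor for the opposite coproduct $\Delta'$. Let $A$ be the algebra generated by $\mathbb T$ and the right legs of $G^{\pm1}$. Consider the following condition.

$(*)$ All legs of $G^{\pm1}$ lie in $U$. For some alternating form $s$, the right legs of $G^{\pm1}-q^{\pm(s+\Omega)}$ lie in $\sum_if_iU^{\le0}$. Finally, $A\subset H$.

A normal twistor has $G=Kq^{s+\Omega}$, so only the inclusion $A\subset H$ needs checking. If $v$ is a lowest vector of weight $\mu$, then (3.2) gives
$$R_F^{-1}(v\otimes v')=K(v\otimes b_\mu v').$$
Hence $b_\mu\in H$. These characters separate the points of $P$, since $b_\beta(\beta)=q^{(\beta,\beta)}$. So $H$ contains $\mathbb T$, and then also the right legs of $K$. Thus a normal twistor satisfies $(*)$.

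Assume $(*)$. The formula $F^{(21)}=R_FG$ shows that the left legs of $F^{\pm1}$ lie in $H$. The cocycle identity for $G$ gives $\Delta(A)\subset A\otimes U$. It follows that $A$ is spanned by products of elements of $\mathbb T$ with homogeneous elements of $A\cap U^-$.

Suppose $f_i\notin A$. Then $G$ has no right legs of weight $-\alpha_i$. So the part of $F=G\mathcal R$ with right legs of that weight is a nonzero multiple of $q^s(e_it_i^{-1}\otimes t_if_i)$. Therefore $e_i\in H$.

For $y\in A\cap U^-$, the coproduct $\Delta y$ has no term $f_i\otimes(\cdots)$. Let $T_i=T''_{i,1}$ be Lusztig's symmetry. By [16, 38.1.6], the vanishing of this term implies $T_i^{-1}yT_i\in U^-$. By [16, 5.3.4],
$$\Delta'(T_i)=(T_i\otimes T_i)E_i,\qquad E_i=\sum_{n\ge0}c_n\,e_i^n\otimes f_i^n,\quad c_0=1,\ c_1\ne0 .$$
Gauge by $T_i^{-1}$. This replaces $H$ by $T_i^{-1}HT_i$, which contains $f_i$. It replaces $G$ by
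$$\tilde G=(T_i\otimes T_i)^{-1}G\,(T_i\otimes T_i)\,E_i .$$
The right legs of $\tilde G$ of weight $-\alpha_i$ come from $E_i$ alone. So the new algebra $\tilde A$ contains $f_i$, and is generated by $f_i$ and $T_i^{-1}AT_i$. Hence $(*)$ holds again.

After steps $i_1,\dots,i_k$, the algebra $A\subset U^{\le0}$ contains nonzero elements of the weights $-s_{i_k}\cdots s_{i_{j+1}}\alpha_{i_j}$. All these weights are negative, so the word $s_{i_1}\cdots s_{i_k}$ is reduced. The process therefore stops, and then $A=U^{\le0}\subset H$.

Now all legs of $F^{\pm1}$ lie in $H\cap U$. So $\Delta(H)\subset H\hat\otimes H$, and $H\cap U$ is a sub-bialgebra of $U$ containing $U^{\le0}$. Lemma A.2 completes the proof. ∎

By Lemma 4.1, $q^{2(\rho,\nu)}$ is a simple eigenvalue of $g_F$ on $V_\nu$. Call $F$ *cyclic* if, for every $\nu$, the corresponding eigenvector generates $V_\nu$ under $H$. This property is gauge invariant.

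**Lemma 4.3.**

1. *Suppose $F_\epsilon\to F_0$ on each $V\otimes V'$, the twistors $F_\epsilon$ $(\epsilon\neq0)$ are gauge equivalent to $F$, and $F_0$ is a cyclic twistor. Then $F$ is cyclic.*
2. *$F$ is cyclic if and only if it is gauge equivalent to some $F_{\omega,\tau,z}$.*

*Proof.* For fixed $\nu$, cyclicity says that finitely many right legs, applied to the eigenvector, span $V_\nu$. These legs and the eigenvector depend continuously on the twistor. This proves 1.

If $F$ is cyclic, put it in the form of Lemma 4.1. The eigenvector is then $v_\nu$. By (3.2), the right legs of $K$ span $N^-$, so $F$ is nondegenerate and Theorem 2.4 applies.

Conversely, let $\tau$ be admissible. If it had a cycle, with sum of roots $\beta$, then (2.5) would give $q^{2(\beta,\mu)}=1$ for all $\mu\in P$, which is false. So $\tau$ has no cycle, and all values of $z$ give equivalent twistors. As $z\to0$ they tend to $q^s$, which is cyclic. Apply 1. ∎

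*Proof of Theorem 2.6.* We show that every constant twistor is cyclic, by induction on $|I|$ with $P$ fixed. Take $F$ as in Lemma 4.2. If $I'=I$, then $H$ acts irreducibly on each $V_\nu$, and $F$ is cyclic.

Otherwise, choose a homomorphism $l:P\to\mathbb Z$ which vanishes on $\alpha_i$ for $i\in I'$ and is positive on the other simple roots. Gauge $F$ by $\epsilon^{-l}\in\mathbb T$. As $\epsilon\to0$, the result tends to a twistor $F_0$ whose legs lie in the Levi subalgebra generated by $\mathbb T$ and the $e_i,f_i$ with $i\in I'$.

Every simple module in the category $\mathcal O$ for $(P,I')$ is a summand of a $U$-module. So $F_0$ is a constant twistor for $(P,I')$. By induction and Lemma 4.3, it is gauge equivalent to some $F_{\omega,\tau,z}$ with $\tau$ inside $I'$. This equivalence restricts to $U$-modules. By Lemma 4.3, $F_0$ is cyclic for $(P,I)$, and hence so is $F$. This proves surjectivity.

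For $F=F_{\omega,\tau,z}$, the element $g_F$ commutes with $q^{2\rho}$. Changing $z$ conjugates it by $\mathbb T$. So on each subspace of fixed degree its eigenvalues are those at $z=0$, and its semisimple part is $q^{2\rho}$. Any gauge transformation between two such twistors is therefore graded. Injectivity follows from part 3 of Theorem 2.4. ∎

## 5 Examples

### 5.1 The face type

Let $P_0=0$ and $z_j=q^{2(\lambda_0,\alpha_j)-4d_j}$. Then $\varphi$ acts on $N^+$ as the automorphism $\varphi_{\lambda_0+\lambda}$ of [1], and $F_z(\lambda)$ is the twistor $F(\lambda_0+\lambda)$ of [1, Theorem 2.2]. By Theorem 2.4, this family, with some $z_j$ allowed to vanish, contains every nondegenerate face type twistor exactly once up to gauge. This holds for every symmetrizable $\mathfrak g$.

### 5.2 The vertex type

Let $\mathfrak g$ be affine, let $P_0$ consist of the weights of level zero, and take the principal grading. Suppose $\tau$ has a cycle, with sum of roots $\beta$. Multiplying (2.5) over the cycle shows that $\beta$ is orthogonal to $P_0$. So $\beta$ is proportional to the null root, and $\tau$ permutes all of $I$ cyclically.

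Hence a nondegenerate graded twistor of vertex type has a cycle invariant only when $\mathfrak g=\widehat{\mathfrak{sl}}_n$ and $\tau(j)=j+k$ with $k$ prime to $n$. The single invariant $\prod z_j$ plays the role of the elliptic nome. For $n\ge3$, (2.5) forces $\omega\ne1$. So the product of [1, §2.3], which is normalized with leading term $1$, must here be supplied with a Cartan factor, as in [6, 7].

### 5.3 A degenerate twistor

The element $F=\mathcal C$ is a face type twistor with $K=1$. The right legs of its inverse $R$ matrix never lower weights. So $F^w$ is degenerate whenever $ws_i>w$ for some $i$. If $W$ is infinite, this happens for every $w$. Thus Theorem 2.5 does not extend to infinite type.

### 5.4 Constant twistors for $\mathfrak{sl}_3$

Let $P$ be the weight lattice, with fundamental weights $\varpi_1,\varpi_2$, and put $p=\omega(\varpi_2,\varpi_1)$. For empty $\tau$, the number $p\in\mathbb C^\times$ is arbitrary. For $\tau(1)=2$, condition (2.5) reads $p^3=q$, and for $\tau(2)=1$ it reads $p^{-3}=q$. So there is one one-parameter family and there are six further classes. They correspond to the multiparameter and Cremmer–Gervais quantum groups which appear in [12].

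## Appendix A. Two lemmas in finite type

The first lemma is a variant of Kronecker's theorem on roots of unity.

**Lemma A.1.** *Let $g\in\hat U$ be invertible. Suppose that $g$ on $V\otimes V'$ is conjugate to $g\otimes g$, and that $\mathrm{tr}_Vg=\mathrm{tr}_Vq^{2\rho}$, for all $V,V'$. Then $g$ and $q^{2\rho}$ have the same eigenvalues on each $V$, with multiplicities.*

*Proof.* Sending $V$ to the formal sum of the eigenvalues of $g$ defines a ring homomorphism $\pi:\mathbb Z[P]^W\to\mathbb Z[\mathbb C^\times]$. Let $\psi^k$ be the $k$-th Adams operation on either ring. Fix $V$, with character $\chi$ and dimension $n$.

Let $d$ be a unitary character of the discrete group $\mathbb C^\times$. Since $\mathbb Z[P]$ is integral over $\mathbb Z[P]^W$, the map $d\circ\pi$ is evaluation at some $t\in\mathbb T$. We have $|\mathrm{ch}\,V_\kappa(t)|\le\dim V_\kappa$ for all $\kappa$.

By Weyl's formula, $\psi^k\chi$ is a sum of at most $n$ terms $\pm\mathrm{ch}\,V_\kappa$ with $|\kappa|=O(k)$. So $\sum_\mu\dim V[\mu]\,t(\mu)^k$ grows polynomially in $k$. This forces $|t(\mu)|\le1$ for all weights $\mu$ of $V$. Thus $|d\pi(\psi^k\chi)|\le n$ for every $d$. By Fourier inversion, all coefficients of $\pi(\psi^k\chi)$ have absolute value at most $n$. The same is clearly true of $\psi^k\pi(\chi)$.

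In both rings $\psi^px\equiv x^p$ modulo a prime $p$. For $p>2n$, congruent elements with coefficients bounded by $n$ are equal. Induction on the number of prime factors gives $\pi(\psi^k\chi)=\psi^k\pi(\chi)$ whenever $k$ is prime to $N=(2n)!$. Applying the tautological map $\mathbb Z[\mathbb C^\times]\to\mathbb C$, we get
$$\mathrm{tr}_V\,g^{1+Nj}=\mathrm{tr}_V\,q^{2(1+Nj)\rho}\qquad(j\ge0).$$
Let $y_1,\dots,y_n$ be the eigenvalues of $g$, and let $x$ be an eigenvalue of $q^{2\rho}$ of multiplicity $r$. Distinct eigenvalues of $q^{2\rho}$ have distinct $N$-th powers. Independence of exponentials in $j$ therefore gives
$$\sum_{y_i^N=x^N}y_i/x=r.$$
This is a sum of roots of unity. It has at least $r$ terms, and exactly $r$ only if all of them equal $1$. The multiplicities $r$ add up to $n$, so equality holds for every $x$. ∎

The second lemma is essentially known (cf. [19]).

**Lemma A.2.** *A sub-bialgebra $D\subset U$ containing $U^{\le0}$ equals $U(\mathfrak p_{I'})$, where $I'=\{i:e_i\in D\}$.*

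*Proof.* Filter $U$ by the number of letters $e_i,f_i$. The algebra $D$ is graded by weight, since it contains $\mathbb T$. If $ce_i\in D$ with $0\ne c\in\mathbb C\mathbb T$, its coproduct shows that $e_i\in D$. So $\mathrm{gr}_1D$ involves no $e_i$ with $i\notin I'$.

The iterated coproduct induces a map $\mathrm{gr}_kU\to(\mathrm{gr}_1U)^{\otimes k}$. It preserves the number of occurrences of each letter, and it is injective because the Drinfeld pairing is nondegenerate. Hence $\mathrm{gr}_kD$ involves no such $e_i$ either. Thus $\mathrm{gr}\,D=\mathrm{gr}\,U(\mathfrak p_{I'})$, and the lemma follows. ∎

## References

1. M. Jimbo, H. Konno, S. Odake, J. Shiraishi. Quasi-Hopf twistors for elliptic quantum groups. *Transform. Groups* 4 (1999). q-alg/9712029.
2. O. Babelon, D. Bernard, E. Billey. A quasi-Hopf algebra interpretation of quantum 3-j and 6-j symbols and difference equations. *Phys. Lett. B* 375 (1996).
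3. C. Frønsdal. Generalization and exact deformations of quantum groups. *Publ. RIMS* 33 (1997); Quasi-Hopf deformations of quantum groups. *Lett. Math. Phys.* 40 (1997).
4. D. Arnaudon, E. Buffenoir, E. Ragoucy, Ph. Roche. Universal solutions of quantum dynamical Yang–Baxter equations. *Lett. Math. Phys.* 44 (1998).
5. P. Etingof, A. Varchenko. Exchange dynamical quantum groups. *Commun. Math. Phys.* 205 (1999).
6. P. Etingof, T. Schedler, O. Schiffmann. Explicit quantization of dynamical r-matrices for finite dimensional semisimple Lie algebras. *J. Amer. Math. Soc.* 13 (2000). math/9912009.
7. P. Etingof, O. Schiffmann. Twisted traces of quantum intertwiners and quantum dynamical R-matrices corresponding to generalized Belavin–Drinfeld triples. *Commun. Math. Phys.* 218 (2001). math/0003109.
8. A. Belavin, V. Drinfeld. Triangle equations and simple Lie algebras. *Soviet Sci. Rev. C* 4 (1984).
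9. O. Schiffmann. On classification of dynamical r-matrices. *Math. Res. Lett.* 5 (1998).
10. B. Kadets, E. Karolinsky, I. Pop, A. Stolin. Classification of quantum groups and Belavin–Drinfeld cohomologies. arXiv:1303.4046.
11. M. Hoshino. Semisimple module categories with fusion rules of the compact flag manifold type. arXiv:2510.12057.
12. C. Ohn. Quantum $SL(3,\mathbb C)$'s with classical representation theory. *J. Algebra* 213 (1999). q-alg/9711005.
13. S. Neshveyev, M. Yamashita. Classification of non-Kac compact quantum groups of $SU(n)$ type. *Int. Math. Res. Not.* (2016). arXiv:1405.6574.
14. S. Neshveyev, L. Tuset. Symmetric invariant cocycles on the duals of $q$-deformations. *Adv. Math.* 227 (2011). arXiv:0902.2365.
15. I. Heckenberger, H.-J. Schneider. Right coideal subalgebras of Nichols algebras and the Duflo order on the Weyl groupoid. *Israel J. Math.* 197 (2013).
16. G. Lusztig. *Introduction to Quantum Groups*. Birkhäuser, 1993.
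17. N. Andruskiewitsch, D. Radford, H.-J. Schneider. Complete reducibility theorems for modules over pointed Hopf algebras. *J. Algebra* 324 (2010). arXiv:1001.3977.
18. C. De Concini, V. Kac. Representations of quantum groups at roots of 1. *Progr. Math.* 92, Birkhäuser, 1990.
19. E. Müller. Finite subgroups of the quantum general linear group. *Proc. London Math. Soc.* 81 (2000).
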